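\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{convention}[lemma]{Convention}

\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}

\newcommand\bC{{\mathbb C}}
\newcommand\bR{{\mathbb R}}
\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cP{{\mathcal P}}
\newcommand\cR{{\mathcal R}}
\newcommand\fm{{\mathfrak m}}
\newcommand\fn{{\mathfrak n}}
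\newcommand\fM{{\mathfrak M}}
\newcommand\fN{{\mathfrak N}}
\newcommand\one{{\mathbf 1}}
\newcommand\ep{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Doplicher--Roberts duality for locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  Call a symmetric tensor $W^*$-category a {\it Haar category} if one of its objects absorbs all others as in Fell's principle, and it admits partial traces that are semifinite over that object and implemented by morphisms. No underlying Hilbert spaces are given, and objects need not be finite-dimensional.

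  We prove that (a) every Haar category has an essentially unique faithful symmetric tensor functor to Hilbert spaces, (b) the automorphism group $G$ of that functor is locally compact, and (c) the absorbing object becomes a multiple of the regular representation of $G$. This gives an intrinsic characterization of the categories of unitary representations of second-countable locally compact groups, and shows that they determine the groups. It extends the duality theorem of Doplicher and Roberts for compact groups.
\end{abstract}

\tableofcontents

\section*{Introduction}

There are two classical ways of recovering information about a compact group from its unitary representations without access to the spaces they act on.
\begin{itemize}
\item If only the fusion rules are kept, the center survives. It is dual to the {\it chain group}, as conjectured by Baumg\"artel and Lled\'o \cite{bl} and proved by M\"uger \cite{mug}.
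\item If the intertwiners and the flips are kept as well, everything survives. By the theorem of Doplicher and Roberts \cite{dr} (see \cite{del} for Deligne's algebraic counterpart), the abstract symmetric tensor category determines the group. Moreover, the categories that occur are precisely those with simple unit in which every object has a conjugate.
\end{itemize}
Chirvasitu \cite{chi} extends the first result to several classes of locally compact groups. Our subject is the second.

\begin{question}
  Which abstract symmetric tensor categories are the categories $\Rep(G)$ of unitary representations of locally compact groups, and do they determine $G$?
\end{question}

The obstacle is that conjugates force finite dimension, whereas a non-compact group may have no non-trivial finite-dimensional unitary representations at all. Two features do persist. One is Fell's absorption property of the regular representation, which \cite[\S 2.1]{chi} also exploits. The other is the existence of partial traces, which can now be infinite. We take these as axioms.

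Below, $XY$ is short for $X\otimes Y$, $\Sigma$ is the symmetry, subscripts indicate the tensor factors a morphism acts on, and primes denote further copies of an object.

\begin{definition}\label{def:haar}
  Let $\cC$ be a symmetric tensor $W^*$-category (Convention \ref{cv:cat}). An object $\Omega\ne 0$ is {\it regular} if for all $X\ne 0$
  \begin{enumerate}[(R1)]
  \item $X\Omega\cong\Omega$;
  \item $\End(X)\otimes 1$ is contained in a type I subfactor of $\End(X\Omega)$.
  \end{enumerate}
  Consider a family of normal faithful operator-valued weights $\Tr_X$ from $\End(XA)$ to $\End(A)$, for $X,A\ne 0$. Write $\fn(X;A)$ for the set of $a\in\End(XA)$ with $\Tr_X(a^*a)$ bounded, and extend $\Tr_X$ linearly to the span $\fm(X;A)$ of $\fn(X;A)^*\fn(X;A)$. The family is a {\it trace} if
  \begin{enumerate}[(T1)]
  \item $\Tr_X((v\otimes a)x(v\otimes a)^*)=a\Tr_Y(x)a^*$ for isometries $v:Y\to X$ and morphisms $a:B\to A$;
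  \item $\Tr_X(x\otimes 1_B)=\Tr_X(x)\otimes 1_B$;
  \item $\Tr_{\one}=\id$ and $\Tr_{XY}=\Tr_Y\circ\Tr_X$;
  \item $\Tr_X(b_{XB}^*\,\Sigma_{XX'}\,a_{XA})=a_{X'A}\,b_{X'B}^*$ for $a\in\fn(X;A)$ and $b\in\fn(X;B)$.
  \end{enumerate}
  $\cC$ is a {\it Haar category} if it has a regular object $\Omega$ and admits a trace such that
  \begin{enumerate}[(H1)]
  \item $\Tr_X$ is semifinite on $\End(X\Omega)$ for all $X\neq 0$;
  \item every $a\in\fn(X;A)$ is {\it implemented} by a morphism $r:A\to EXA$, for some object $E$:
    \begin{equation*}
      \Tr_X(a_{XA}^*\,y\,a_{XA})=r_A^*(1_E\otimes y)r_A\quad\text{for all $B$ and all }y\in\End(XAB).
    \end{equation*}
  \end{enumerate}
\end{definition}

Conditions (T1)--(T4) adapt the axioms of Joyal, Street and Verity \cite{jsv} to positive operators, (T4) being a regularized form of $\Tr_X\Sigma=1$. Condition (H2) is what remains of the existence of conjugates. Note that the isomorphisms in (R1) and the subfactors in (R2) are subject to no compatibility requirement.

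A regular object is unique up to isomorphism. Its subobjects form a tensor ideal $\cC_{reg}\subseteq\cC$, and we call $\cC$ {\it saturated} if it is the multiplier category of that ideal (Definition \ref{def:sat}). The results of the paper add up to

\begin{theorem}\label{th:main}
  Let $\cC$ be a Haar category.
  \begin{enumerate}[(a)]
  \item There is a faithful normal symmetric tensor functor $F$ from $\cC$ to Hilbert spaces, unique up to unitary monoidal isomorphism: Theorems \ref{th:exist} and \ref{th:group}.
  \item $G:=\Aut(F)$ is a second-countable locally compact group. The induced functor $\cC\to\Rep(G)$ sends $\Omega$ to an infinite multiple of the regular representation, and restricts to an equivalence $\cC_{reg}\simeq\Rep(G)_{reg}$: Theorem \ref{th:group}.
  \item That functor is an equivalence $\cC\simeq \Rep(G)$ if and only if $\cC$ is saturated: Theorem \ref{th:sat}.
  \end{enumerate}
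  The map $G\mapsto\Rep(G)$ is a bijection from isomorphism classes of second-countable locally compact groups to equivalence classes of saturated Haar categories: Corollary \ref{cor:bij}.
\end{theorem}

The duality theorems for general locally compact groups known to me all take the Hilbert spaces as given. This is so for Tatsuuma's theorem \cite{tat}, for the characterizations of group algebras by Takesaki \cite{tak69} and by Baaj and Skandalis \cite{bs}, and for the theory of regular objects of Doplicher, Pinzari and Roberts \cite{dpr,pr}, which is the closest precedent for our axioms. As in the compact case, the main difficulty here is the construction of $F$.

That construction starts from the following observation. A normal state $\rho$ on the operators of the regular representation gives permutation-invariant states $\rho^{\otimes n}$ on $\End(\Omega^n)$, and fixing $\rho$ breaks the symmetry from $G$ to a compact subgroup. We show that such a sequence of states on an abstract $\cC$ likewise reduces the problem to the Doplicher--Roberts theorem (which we use, and do not reprove). The hard part is to find a sequence that is {\it normal}, since averaging over permutations lets the tensor factors drift infinitely far apart. We first find an observable on which finitely many factors nearly agree, and then increase their number indefinitely, with summable errors.

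Several ingredients are adapted from elsewhere. The first step conditions on a remote subsystem, as in the boundary theory of random walks \cite{kv}, and uses Petz's approach to sufficient subalgebras \cite{petz86}. The second uses the generalized conditional expectations of Accardi--Cecchini and Petz \cite{ac,petz84}; it was suggested by the no-broadcasting theorem \cite{nb} and by reconstruction in branching processes \cite{ks}. The treatment of permutation-invariant states follows St{\o}rmer \cite{sto} and Raggio--Werner \cite{rw}.

\section{Preliminaries}\label{se:prel}

Groups are second-countable, Hilbert spaces are separable, and representations are unitary. The left regular representation of $G$ is $\lambda_G$, and $\Hilb$ is the category of Hilbert spaces.

\begin{convention}\label{cv:cat}
  A {\it symmetric tensor $W^*$-category} is an essentially small $W^*$-category \cite{glr} with subobjects and countable direct sums, whose endomorphism algebras have separable preduals, equipped with a separately normal, $*$-preserving tensor product and a unitary symmetry. The associativity and unit constraints are unitary and will be suppressed. {\it Tensor functors} are normal $*$-functors with unitary monoidal constraints that respect the symmetries. A {\it fiber functor} is a faithful tensor functor to $\Hilb$.
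\end{convention}

We use compact-group duality in the following form.

\begin{theorem}[{\cite[Theorem 6.1]{dr}}]\label{th:dr}
  Consider a symmetric tensor $C^*$-category with subobjects, finite direct sums and $\End(\one)=\bC$. Suppose that for each object $P$ there are an object $\overline P$ and a morphism $r:\one\to\overline PP$ such that, with $\overline r:=\Sigma r$,
  \begin{equation*}
    (\overline r^*\otimes 1)(1\otimes r)=1_P,\qquad (r^*\otimes 1)(1\otimes\overline r)=1_{\overline P}.
  \end{equation*}
  Then the category is equivalent to that of finite-dimensional representations of a compact group (not necessarily second-countable).
\end{theorem}

For modular theory we refer to \cite[Chapters VI--IX]{tak2}, and abbreviate `normal, faithful, semifinite' to {\it nfs}. An nfs weight $\psi$ on $N$ has a GNS map $\Lambda:\fn_\psi\to L^2(N)$ and modular objects $J$, $\Delta$ and $\sigma_t$. We have $xJ\Lambda(y)=JyJ\Lambda(x)$ for $x,y\in\fn_\psi$, and $J\Lambda(x)=\Lambda(\sigma_{i/2}(x)^*)$ for analytic $x\in\fn_\psi$.

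Let $T$ be an nfs operator-valued weight from $N$ to $M\subseteq N$, let $\phi$ be an nfs weight on $M$, and put $\psi:=\phi\circ T$. The following facts are in \cite{haa} and \cite[\S 10]{en}.
\begin{enumerate}[(M1)]
\item The weight $\psi$ is nfs, and its modular group extends that of $\phi$ and commutes with $T$. Composition with $T$ leaves Connes cocycles unchanged. The space $T(\fm_T)$ is weakly dense in $M$, and $\fm_T$ contains an {\it approximate unit}, i.e. positive contractions converging strongly to $1$.
\item For $c\in\fn_T$, the map $L_c:\Lambda(d)\mapsto\Lambda(cd)$ is a bounded right $M$-linear operator $L^2(M)\to L^2(N)$. We have $L_{b}^*L_c=T(b^*c)$, and the ranges of the $L_c$ span a dense subspace. We write $R_c:=JL_cJ$; this operator is left $M$-linear.
\end{enumerate}
If $\phi$ is a state then $\Lambda(\fm_T)$ is a core for $\Delta^{1/2}$, being a dense $\Delta^{it}$-invariant subspace of its domain. We also need the following criterion.

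\begin{lemma}\label{le:detect}
  A positive $y\in N$ lies in $\fm_T$ if and only if the operators $R_c^*yR_c$, for $c$ in the unit ball of $\fn_T$, are uniformly bounded. In that case $R_c^*yR_c\to T(y)$ weakly along any approximate unit.
\end{lemma}
\begin{proof}
  For $x,c\in\fn_T$ and $d,e\in\fn_\phi$ we have
  \begin{equation*}
    xeR_cJ\Lambda(d)=JcdJ\Lambda(xe)=JcJL_xJdJ\Lambda(e)=JcJL_xeJ\Lambda(d).
  \end{equation*}
  Letting $e\to 1$ gives $xR_c=JcJL_x$. Thus $R_c^*x^*xR_c=L_x^*Jc^*cJL_x$, which proves the `only if' part and the last claim.

  Conversely, let $K$ be a uniform bound. Smoothing an approximate unit by the modular group against a fixed Gaussian gives an approximate unit of analytic elements $c$ for which the $k:=\sigma_{-i/2}(c)$ are bounded and converge strongly to $1$. For analytic $d\in\fn_\phi$ we have $R_c\Lambda(d)=\Lambda(dk)$, so $\psi(k^*d^*ydk)\le K\phi(d^*d)$. By lower semicontinuity $\phi(d^*T(y)d)\le K\phi(d^*d)$. The vectors $\Lambda(d)$ are dense, hence $T(y)\le K$.
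\end{proof}

\section{Haar categories}\label{se:haar}

\subsection{Generalities}

\begin{example}\label{ex:rep}
  $\Rep(G)$ is a Haar category for every locally compact $G$, with $\Omega=\lambda_G^{\oplus\infty}$. Indeed, for $x\in B(X)$ let $\widetilde x\in\End(X\lambda_G)$ be multiplication by the function $g\mapsto gxg^{-1}$. These operators form a type I factor containing $\End(X)\otimes 1$, which gives (R2), and (R1) is Fell's principle. The ordinary partial trace commutes with the action of $G$ and satisfies (T1)--(T3), and (T4) is checked on elementary tensors. The $\widetilde p$, for finite-rank projections $p$, have bounded trace and increase to $1$, whence (H1). Finally, for (H2) take $E=\overline X$ and, for an orthonormal basis $(e_i)$ of $X$,
  \begin{equation}\label{eq:transp}
    r\zeta=\sum_i\overline{e_i}\otimes a(e_i\otimes\zeta).
  \end{equation}
\end{example}

\begin{remark}
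  Conditions (R2) and (H2) rule out two kinds of near-examples. The former is aimed at representations of ergodic measured equivalence relations, which satisfy all the other axioms. The latter excludes ``halves'' of representation categories, such as that generated by one of the two infinite-dimensional irreducible representations of the connected $ax+b$ group.
\end{remark}

From now on $\cC$ is a Haar category with a fixed trace. By (R1), tensor products of non-zero objects are non-zero, so we can regard $\End(A)$ as a subalgebra of $\End(XA)$. Also $\Omega\cong\Omega^n\cong\Omega^{\oplus m}$ for $n\geq 1$ and $1\le m\le \infty$, and $\Tr_X$ is nfs on $\End(XA)$ whenever $A\cong\Omega$. Using the symmetry we can trace out any tensor factor, and by (T1) and (T3) the order in which we do so is immaterial.

\begin{lemma}\label{le:ident}
  \begin{enumerate}[(a)]
  \item For $a\in\fm(X;A)$ and $b\in\fm(X;B)$ we have $\Tr_X(a_{XA}b_{XB})=\Tr_X(b_{XB}a_{XA})$.
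  \item If $r$ implements $a\in\fn(X;A)$ then
    \begin{equation}\label{eq:zig}
      r_{A'}^*\,\Sigma_{XX'}\,r_A=a_{X'A}\,a_{X'A'}^*\quad\text{in }\End(X'AA').
    \end{equation}
  \end{enumerate}
\end{lemma}
\begin{proof}
  (a) The element $b_{XB}\Sigma_{XX'}a_{XA}=\Sigma_{XX'}a_{XA}b_{X'B}$ lies in both $\fm(X;X'AB)$ and $\fm(XX';AB)$. By (T4) its trace over $X$ is $a_{X'A}b_{X'B}\in\fm(X';AB)$. Now (T3) applies to any element for which all three traces are defined, as one sees by writing everything in terms of positive elements and moving the negative terms across. So
  \begin{equation*}
    \Tr_X(a_{XA}b_{XB})=\Tr_{XX'}(\Sigma_{XX'}a_{XA}b_{X'B}).
  \end{equation*}
  Conjugation by $\Sigma_{XX'}$ preserves the right-hand side by (T1), and interchanges the roles of $a$ and $b$.

  (b) The left-hand side is $\Sigma_{AA'}r_A^*\Sigma_{AA'}\Sigma_{XX'}r_A$, which by (H2) equals $\Tr_X(a_{XA'}^*\Sigma_{XX'}a_{XA})$. Apply (T4).
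\end{proof}

No trace appears in \eqref{eq:zig}, and as a consequence fiber functors preserve traces automatically.

\begin{lemma}\label{le:pres}
  Let $F$ be a fiber functor and let $r$ implement $a\in\fn(X;A)$. Then
  \begin{equation}\label{eq:pres}
    \Tr_{FX}(F(a)^*yF(a))=F(r)^*(1\otimes y)F(r)\quad\text{for all }y\in B(FX\otimes FA).
  \end{equation}
  In particular $F$ maps $\fm(X;A)$ into $\fm(FX;FA)$, and commutes with the traces there.
\end{lemma}
\begin{proof}
  Apply $F$ to \eqref{eq:zig}, multiply on the left by $\Sigma_{AA'}$, and take matrix coefficients at elementary tensors. For $y=\langle\,\cdot\,,\xi'\otimes\eta'\rangle\,\xi\otimes\eta$ and an orthonormal basis $(e_i)$ of $FX$ the result reads
  \begin{equation*}
    \langle(1\otimes y)F(r)\zeta,F(r)\zeta'\rangle=\sum_i\langle yF(a)(e_i\otimes\zeta),F(a)(e_i\otimes\zeta')\rangle.
  \end{equation*}
  By linearity this holds for all $y$ supported on a product of two finite-dimensional subspaces. Letting such $y$ increase to $1$ shows that $\Tr_{FX}F(a^*a)=F(r^*r)=F(\Tr_X(a^*a))$. Both sides of \eqref{eq:pres} are then bounded and normal in $y$, so they agree everywhere.
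\end{proof}

\subsection{Recovery maps}

The next result says that the generalized conditional expectations of \cite{ac,petz84} can be applied to one tensor factor, compatibly with whatever other factors are present. It will be used for both the existence and the uniqueness of fiber functors.

\begin{proposition}\label{pr:rec}
  Let $F$ be either the identity of $\cC$ or a fiber functor. Let $A\cong\Omega$, let $E\ne 0$ be an object of the target of $F$, and let $\varphi$ be a faithful normal state on $\End(FA\otimes E)$. For $0\ne Z\in\cC$ consider the inclusion
  \begin{equation*}
    M_Z:=\End(ZA)\subseteq N_Z:=\End(FZ\otimes FA\otimes E).
  \end{equation*}
  There are normal unital completely positive maps $\cR_Z:N_Z\to M_Z$, compatible with unitary isomorphisms of $Z$, such that
  \begin{enumerate}[(a)]
  \item $\varphi\circ\cR_{\one}=\varphi$;
  \item $\cR_Z$ is an $\End(Z)$-bimodule map;
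  \item $\cR_{YZ}(1\otimes y)=1\otimes\cR_Z(y)$ for $y\in N_Z$;
  \item $\Tr_Y\cR_{YZ}(y)=\cR_Z(\Tr_{FY}y)$ for positive $y\in N_{YZ}$ with $\Tr_{FY}y$ bounded.
  \end{enumerate}
\end{proposition}
\begin{proof}
  Equip $M_Z$ and $N_Z$ with the nfs weights $\varphi\circ\Tr_Z$ and $\varphi\circ\Tr_{FZ}$. These agree on $\fm(Z;A)$, by (T2) and Lemma \ref{le:pres}. So $\Lambda(x)\mapsto\Lambda(x)$, for $x\in\fn(Z;A)$, extends to a left $M_Z$-linear isometry $U_Z:L^2(M_Z)\to L^2(N_Z)$. The isometry $V_Z:=JU_ZJ$ is right $M_Z$-linear, and we set
  \begin{equation*}
    \cR_Z(y):=V_Z^*yV_Z\in M_Z.
  \end{equation*}
  Then (a) holds because $V_{\one}\Lambda(1)=\Lambda(1)$. A unitary $u\in\End(Z)$ centralizes both weights by (T1), so that $\Lambda(xu^*)=JuJ\Lambda(x)$ in both spaces. Hence $V_Zu=uV_Z$, which gives (b).

  For $c\in\fn(Y;ZA)$ we have the operators of (M2) for both $M_Z\subseteq M_{YZ}$ and $N_Z\subseteq N_{YZ}$. By definition $U_{YZ}L_c=L_cU_Z$, so $V_{YZ}R_c=R_cV_Z$ and
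  \begin{equation}\label{eq:rvr}
    R_b^*\cR_{YZ}(y)R_c=V_Z^*R_b^*yR_cV_Z,\qquad b,c\in\fn(Y;ZA),\ y\in N_{YZ}.
  \end{equation}
  If $y\in N_Z$, the right-hand side is
  \begin{equation*}
    V_Z^*J\Tr_Y(b^*c)JyV_Z=J\Tr_Y(b^*c)J\cR_Z(y)=R_b^*\cR_Z(y)R_c.
  \end{equation*}
  The ranges of the $R_c$ are total, so this proves (c). For (d), put $b=c$ in \eqref{eq:rvr} and apply Lemma \ref{le:detect}, first on the right and then on the left.
\end{proof}

We note one more formula. If $y\in N_Z$ is a linear combination of positive elements with bounded $\Tr_{FZ}$, then $\cR_Z(y)\in\fm(Z;A)$ by (d), and
\begin{equation}\label{eq:lamr}
  \Lambda(\cR_Z(y))=V_Z^*\Lambda(y).
\end{equation}
Indeed, for $c\in\fn(Z;A)$ the operator $JcJ$ sends both sides to $V_Z^*yJ\Lambda(c)$.

\section{Existence of fiber functors}\label{se:exist}

The goal here is

\begin{theorem}\label{th:exist}
  Every Haar category has a fiber functor.
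\end{theorem}

The proof is given in \S\ref{subse:finite}, once the states described in the introduction have been constructed.

\subsection{Almost sufficient subalgebras}

Let $P\subseteq N$ be von Neumann algebras, $\omega$ a faithful normal state on $N$, and $\psi$ an nfs weight on $N$ whose restriction to $P$ is semifinite. For an intermediate algebra $P\subseteq M\subseteq N$ we regard $L^2(M,\psi)$ as a subspace of $L^2(N,\psi)$. We write $\xi_M$ for the vector in the natural cone of $L^2(M,\psi)$ that represents $\omega|_M$.

\begin{lemma}\label{le:stab}
  There is an increasing function $q$ from intermediate algebras to $[0,1]$ with the following property. For every $\ep>0$ there is $\delta>0$ such that
  \begin{equation*}
    M\subseteq M_1\ \text{ and }\ q(M_1)-q(M)<\delta\quad\Longrightarrow\quad\|\xi_M-\xi_{M_1}\|<\ep.
  \end{equation*}
\end{lemma}
\begin{proof}
  Let $D_M$ be the relative modular operator on $L^2(M)$, so that $JD_M^{1/2}$ is the closure of $x\xi_M\mapsto\Lambda(x^*)$. It is injective. Given $M\subseteq M_1$, abbreviate the corresponding objects as $\xi,D$ and $\xi_1,D_1$. There are three isometries $L^2(M)\to L^2(M_1)$: the inclusion $U$, its conjugate $V:=JUJ$, and $W:x\xi\mapsto x\xi_1$. By the definitions,
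  \begin{equation}\label{eq:dw}
    D_1^{1/2}W\supseteq VD^{1/2}\qquad\text{and}\qquad\|\xi-\xi_1\|^2=2-2\re\langle V\xi,\xi_1\rangle.
  \end{equation}
  For $s>0$ put
  \begin{equation*}
    q_s(M):=\langle(s+D)^{-1}\xi,\xi\rangle=\max_\eta\left(2\re\langle\eta,\xi\rangle-s\|\eta\|^2-\|D^{1/2}\eta\|^2\right).
  \end{equation*}
  The maximum is attained at $(s+D)^{-1}\xi$. Inserting the image of this vector under $W$ into the expression for $M_1$ and completing the square, we get
  \begin{equation}\label{eq:gap}
    s\,\|W(s+D)^{-1}\xi-(s+D_1)^{-1}\xi_1\|^2\le q_s(M_1)-q_s(M).
  \end{equation}
  In particular $q_s$ is increasing. Set $q:=\sum_{k\ge 1}2^{-k}q_{s_k}$, where $(s_k)$ enumerates the rationals in $[1,2]$.

  We have $sq_s(P)\le sq_s(M)\le sq_s(N)$. The left-hand side tends to $1$ as $s\to\infty$, and the right-hand side tends to $0$ as $s\to 0$. The spectral measures of the $D_M$ at $\xi_M$ are therefore uniformly tight on $(0,\infty)$. So, given $\kappa>0$, there is $h\in C_c(0,\infty)$ with $0\le h\le 1$ and $\|h(D_M)\xi_M-\xi_M\|<\kappa$ for all $M$.

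  Now consider a sequence of pairs $M\subseteq M_1$ with $q(M_1)-q(M)\to 0$. The functions $(s_k+\,\cdot\,)^{-1}$ span a dense subspace of $C_0[0,\infty)$, because the Stieltjes transform of a measure is analytic and determines the measure. So \eqref{eq:gap} gives $\|Wg(D)\xi-g(D_1)\xi_1\|\to 0$ for all $g\in C_0[0,\infty)$. Taking $g(t)=t^{-1/2}h(t)$ and using \eqref{eq:dw},
  \begin{equation*}
    \langle Vh(D)\xi,h(D_1)\xi_1\rangle=\langle Wg(D)\xi,D_1^{1/2}h(D_1)\xi_1\rangle=\|h(D_1)\xi_1\|^2+o(1).
  \end{equation*}
  Hence $\liminf\re\langle V\xi,\xi_1\rangle\ge 1-4\kappa$. As $\kappa$ is arbitrary, $\|\xi-\xi_1\|\to 0$.
\end{proof}

Let $X,Y,Z\cong\Omega$ and let $\omega$ be a faithful normal state on $\End(XYZ)$. We use the same letter for its restrictions. With respect to the weight $\psi=\omega\circ\Tr_X$, define
\begin{equation*}
  d(X,Z\mid Y):=\|\xi_{\End(XY)}-\xi_{\End(XYZ)}\|.
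\end{equation*}
This measures how much $Z$ adds to what $Y$ knows about $X$. Its classical analogue is the Hellinger distance between $p(x,y,z)$ and $p(x,y)p(y,z)/p(y)$, and it has the same symmetry.

\begin{lemma}\label{le:bayes}
  $d(X,Z\mid Y)=d(Z,X\mid Y)$.
\end{lemma}
\begin{proof}
  Keep the notation of the preceding proof, with $M=\End(XY)$ and $M_1=\End(XYZ)$. By \eqref{eq:dw} and the three-lines theorem, $D_1^zWD^{-z}$ extends to a contraction for $0\le\re z\le 1/2$, and this contraction is $V$ at $z=1/2$. The function $h(z):=\langle D_1^zWD^{-z}\xi,\xi_1\rangle$ is continuous on that strip and analytic inside, and $d(X,Z\mid Y)^2=2-2\re h(1/2)$. Let $\widetilde h$ be the corresponding function for $d(Z,X\mid Y)$.

  Consider the weights $\alpha:=\omega\circ\Tr_X$, $\beta:=\omega\circ\Tr_Z$ and $\gamma:=\omega\circ\Tr_{XZ}$ on $M_1$. Identify weights with their spatial derivatives, so that $[D\alpha:D\omega]_t=\alpha^{it}\omega^{-it}$ and so on. Composing with $\Tr_Z$ and using (M1) and (T3), we have $[D\alpha|_M:D\omega|_M]_t=[D\gamma:D\beta]_t$. Therefore
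  \begin{equation*}
    h(it)=\omega\left(\omega^{-it}\alpha^{it}\gamma^{-it}\beta^{it}\right),\qquad\widetilde h(it)=\omega\left(\omega^{-it}\beta^{it}\gamma^{-it}\alpha^{it}\right).
  \end{equation*}
  Since $\omega$ is invariant under its modular group, $\widetilde h(it)=\overline{h(-it)}$. By analytic continuation $\widetilde h(1/2)=\overline{h(1/2)}$.
\end{proof}

\subsection{Shared observables}

In this subsection and the next, $Z$ denotes a copy of $\Omega$. Given a normal state $\varphi$ on $\End(B)$ we write $\|x\|_\varphi^2:=\varphi(\Tr_Z(x^*x))$ for $x\in\fn(Z;B)$. For fixed $x$ this depends norm-continuously on $\varphi$.

\begin{definition}
  A {\it system of length $\ell$} is a triple $(A,\varphi,f)$ consisting of
  \begin{itemize}
  \item an object $A\cong\Omega$;
  \item a faithful normal permutation-invariant state $\varphi$ on $\End(A^\ell)$;
  \item a self-adjoint $f\in\fm(Z;A)$ with $\Tr_Z(f^2)\le 1$.
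  \end{itemize}
  We write $f_i$ for $f$ acting on $Z$ and the $i$-th copy of $A$.
\end{definition}

\begin{proposition}\label{pr:seed}
  For every $\ell\ge 2$ there are systems of length $\ell$ with $\|f_1-f_2\|_\varphi/\|f_1\|_\varphi$ arbitrarily small.
\end{proposition}
\begin{proof}
  Fix a small $\ep>0$. Take copies $A_1,\dots,A_\ell,T$ of $\Omega$, and put $S:=A_1\cdots A_\ell$ and $E_i:=\bigotimes_{j\ne i}A_j$. Fix a faithful normal state $\omega$ on $\End(ST)$. Using $\Omega\cong\Omega^\ell$ repeatedly, split $T$ into tensor factors $T_v\cong\Omega$ indexed by the words $v$ in $\{1,\dots,\ell\}$, so that $T_\emptyset=T$ and $T_v=T_{v1}\cdots T_{v\ell}$.

  \medskip

  {\bf Step 1: choosing $Z$.} For each $i$ let $q^i$ be the function given by Lemma \ref{le:stab} for $\End(S)\subseteq\End(ST)$ and the weight $\omega\circ\Tr_{E_i}$. Choose $v$ so that $\sum_iq^i(\End(ST_v))$ is very close to its infimum over all words, and set $Z:=T_{v1}$. If $u$ begins with $v2$ then
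  \begin{equation*}
    \End(ST_u)\subseteq\End(SZT_u)\subseteq\End(ST_v),
  \end{equation*}
  and each $q^i$ is almost constant on this chain. For a suitable $v$, then, Lemmas \ref{le:stab} and \ref{le:bayes} give
  \begin{equation}\label{eq:far}
    d(Z,E_i\mid A_iT_u)=d(E_i,Z\mid A_iT_u)<\ep\quad\text{for all $i$ and all such $u$}.
  \end{equation}

  {\bf Step 2: $\ell$ disjoint factors with the same information about $Z$.} From here on the weight is $\psi:=\omega\circ\Tr_Z$, and $\xi_Y$ is short for $\xi_{\End(ZY)}$. Let $q$ be the function given by Lemma \ref{le:stab} for $\End(ZS)\subseteq\End(ZST_{v2})$. Among the words beginning with $v2$, choose $w$ so that $q(\End(ZST_w))$ is nearly minimal. Then $\|\xi_{ST_{wi}}-\xi_{ST_w}\|<\ep$ for all $i$. Put $B_i:=A_iT_{wi}$ and $B:=B_1\cdots B_\ell=ST_w$. Together with \eqref{eq:far} for $u=wi$ we obtain
  \begin{equation}\label{eq:close}
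    \|\xi_{B_i}-\xi_B\|<2\ep.
  \end{equation}

  {\bf Step 3: from vectors to observables.} Equip $\fm(Z;B)$ with the pre-Hilbert norm given by $\|x\|_\#^2:=\psi(x^*x)+\psi(xx^*)$, which is the graph norm of $\Delta^{1/2}$ on a core. The functional $\mu(x):=\langle\Lambda(x),\xi_B\rangle$ has squared norm $\langle(1+\Delta)^{-1}\xi_B,\xi_B\rangle$. This equals $1/2$, because $J\xi_B=\xi_B$ and $J(1+\Delta)^{-1}J=1-(1+\Delta)^{-1}$.

  The same computation applies to each $B_i$. So by \eqref{eq:close} there are $x_i\in\fm(Z;B_i)$ with $\|x_i\|_\#=1$ and $\mu(x_i)>2^{-1/2}-2\ep$. All of these lie within $\sqrt{6\ep}$ of the unit vector that represents $\sqrt2\mu$ in the completion. Note that $\|x\|_\#^2=2\|\re x\|_\omega^2+2\|\im x\|_\omega^2$. Taking either the real parts of all the $x_i$ or their imaginary parts, we get self-adjoint $h_i\in\fm(Z;B_i)$ with
  \begin{equation*}
    \|h_1\|_\omega\ge 1/2,\qquad\|h_i-h_j\|_\omega<4\sqrt\ep.
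  \end{equation*}

  {\bf Step 4: symmetrization.} Let $A:=\bigoplus_iB_i$ and $f:=\bigoplus_ih_i$. The object $B$ is a summand of $A^\ell$, so $\omega$ gives a state on $\End(A^\ell)$. Let $\varphi$ be its average over all permutations. Then $\|f_1\|_\varphi>1/2-4\sqrt\ep$ and $\|f_1-f_2\|_\varphi<4\sqrt\ep$. These inequalities survive mixing $\varphi$ with a small multiple of a faithful invariant state. Finally, rescale $f$ so that $\Tr_Z(f^2)\le 1$.
\end{proof}

The observables just produced change as $\ell$ and $\ep$ do, and there is no reason for them to converge. We will instead fix one of them and copy it. What makes this possible is that an observable shared with another factor almost commutes with the state.

\begin{lemma}\label{le:third}
  Let $Y,C\cong\Omega$ and let $\varphi$ be a faithful normal state on $\End(YC)$. If $f\in\fm(Z;Y)$ and $h\in\fm(Z;C)$ are self-adjoint then, in $L^2(\End(ZY),\varphi\circ\Tr_Z)$,
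  \begin{equation*}
    \|J\Lambda(f)-\Lambda(f)\|\le 3\|f-h\|_\varphi.
  \end{equation*}
\end{lemma}
\begin{proof}
  Put $\ep:=\|f-h\|_\varphi$ and $\xi:=\Lambda(f)$, so that $J\xi=\Delta^{1/2}\xi$. Let $\eta$ be the orthogonal projection of $\Lambda(h)\in L^2(\End(ZYC))$ onto $L^2(\End(ZY))$. Then $\|\xi-\eta\|\le\ep$. By Lemma \ref{le:ident}(a) we have $\langle\Lambda(x^*),\eta\rangle=\langle\eta,\Lambda(x)\rangle$ for $x\in\fm(Z;Y)$. These $\Lambda(x)$ form a core for $\Delta^{1/2}$, so $\eta=\Delta^{1/2}J\eta$. With $p:=1_{(0,1]}(\Delta)$ it follows that
  \begin{equation*}
    (1-\Delta)p\xi=p(\xi-\eta)+\Delta^{1/2}pJ(\eta-\xi)
  \end{equation*}
  has norm at most $2\ep$. Hence so does $(1-\Delta^{1/2})p\xi=p\zeta$, where $\zeta:=\xi-J\xi$. Since $J\zeta=-\zeta$ and $JpJ\ge 1-p$, we get $\|\zeta\|\le\sqrt2\|p\zeta\|\le 3\ep$.
\end{proof}

\begin{proposition}\label{pr:copy}
  Let $(A,\varphi,f)$ be a system of length $\ell\ge 3$, let $\ep:=\|f_1-f_2\|_\varphi$, and let $k\ge 1$. Call the first $\ell-1$ factors of $A^{\ell-1}A^{2^k}$ old and the others new. There is a normal state $\theta$ on $\End(A^{\ell-1}A^{2^k})$ such that
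  \begin{itemize}
  \item $\theta$ agrees with $\varphi$ on the product of the old factors, and with the one-factor marginal of $\varphi$ on each new factor;
  \item $\theta$ is invariant under permutations of the new factors;
  \item $\|f_i-f_j\|_\theta^2\le\ep^2+14k\ep\|f_1\|_\varphi$ whenever $i$ is old and $j$ is new.
  \end{itemize}
\end{proposition}
\begin{proof}
  Apply Proposition \ref{pr:rec} with $F=\id$, $E=A$ and the restriction of $\varphi$ to $\End(A^2)$. Comparing $f_1$ with $f_3$, Lemma \ref{le:third} shows that $J$ moves $\Lambda(f_1)$ by at most $3\ep$, both in $L^2(M_Z)$ and in $L^2(N_Z)$. So $V_Z\Lambda(f)=JU_ZJ\Lambda(f)$ is within $6\ep$ of $\Lambda(f_1)$ and within $7\ep$ of $\Lambda(f_2)$. By \eqref{eq:lamr},
  \begin{equation}\label{eq:seven}
    \|\cR_Z(f_j)-f\|_\varphi\le 7\ep,\qquad j=1,2.
  \end{equation}

  Suppose $\rho$ is a normal state on some $\End(CA)$ that agrees with $\varphi$ on $\End(A)$. To {\it duplicate} $A$ is to replace $\rho$ by the state $\rho':=\rho\circ\cR_C$ on $\End(CA^2)$. By parts (a)--(c) of Proposition \ref{pr:rec}, $\rho'$ agrees with $\rho$ on $\End(C)$ and with $\varphi$ on $\End(A^2)$. For self-adjoint $h\in\fm(Z;C)$ and $j=1,2$, parts (b)--(d) give $\rho'(\Tr_Z(hf_j))=\rho(\Tr_Z(h\cR_Z(f_j)))$. Expanding the squares and using \eqref{eq:seven},
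  \begin{equation*}
    \|h-f_j\|_{\rho'}^2\le\|h-f\|_\rho^2+14\ep\|h\|_\rho.
  \end{equation*}
  Now start from $\varphi$, duplicate the last factor, then duplicate each of its two descendants, and continue for $k$ generations. Take $h=f_i$ with $i$ old in the displayed inequality. Each new factor arises through $k$ duplications, and duplicating other factors does not affect its joint state with the old ones. This gives the required bound, which survives averaging over the permutations of the new factors.
\end{proof}

\subsection{Normal exchangeable states}

\begin{definition}
  An {\it exchangeable state} on an object $X$ is a family $\chi$ of permutation-invariant states on the algebras $\End(X^n)$, $n\ge 1$, with $\chi(x\otimes 1)=\chi(x)$. It is {\it normal} if each member of the family is, and {\it multiplicative} if $\chi(x\otimes y)=\chi(x)\chi(y)$.
\end{definition}

\begin{proposition}\label{pr:exch}
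  $\Omega$ has a normal multiplicative exchangeable state.
\end{proposition}
\begin{proof}
  A system $(A,\varphi,f)$ of length $\ell$ defines, for $n\le\ell$, normal positive functionals
  \begin{equation}\label{eq:mom}
    \omega_n(x):=\varphi\left(\Tr_{Z^n}(\Pi x\Pi)\right),\quad x\in\End(Z^n),\qquad\text{where }\Pi:=\prod_{i=1}^nf_{Z_iA_i}.
  \end{equation}
  Here $Z_i$ and $A_i$ are the $i$-th copies of $Z$ and $A$, so the factors of $\Pi$ commute.

  \medskip

  {\bf Step 1: a convergent sequence of systems.} Define $\delta_j>0$ by $\delta_j^2=4^{-j}+28(3j+9)2^{-j}$, and fix $j_0\ge 2$ with $\sum_{j\ge j_0}\delta_j<1/4$. By Proposition \ref{pr:seed} there is a system of length $2^{j_0}$ with $\|f_1-f_2\|_\varphi<2^{-j_0}c$, where $c:=\|f_1\|_\varphi\in(0,1]$. We construct systems of length $2^j$ for all $j\ge j_0$, satisfying
  \begin{equation*}
    \|f_1-f_2\|_\varphi<2^{-j}c,\qquad\big|\,\|f_1\|_\varphi-c\,\big|\le 2c\sum_{j_0\le i<j}\delta_i.
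  \end{equation*}
  In particular $c/2\le\|f_1\|_\varphi\le 2c$ throughout.

  Given the $j$-th system, apply Proposition \ref{pr:copy} with $k=3j+9$. Group the new factors into $2^{j+1}$ blocks $A':=A^m$, with $m=4^{j+4}$. Let $f'\in\fm(Z;A')$ be the average of the $m$ copies of $f$; the square is operator convex, so $\Tr_Z(f'^2)\le 1$. We have $\|f'_{i'}-f_i\|_\theta\le\delta_jc$ for every block $i'$ and every old factor $i$. By permutation invariance, $f'_1-f'_2$ is an average of $m$ mutually orthogonal differences of copies of $f$, so
  \begin{equation*}
    \|f'_1-f'_2\|_\theta\le 4c/\sqrt m=2^{-j-2}c.
  \end{equation*}

  For $n<2^j$, form $\Pi$ from $n$ old factors and $\Pi'$ from $n$ blocks. Then $\Pi-\Pi'$ is a sum of $n$ products of commuting operators. In the $i$-th product one factor is $f_{Z_iA_i}-f'_{Z_iA'_i}$, and each of the others has a square whose trace over its own copy of $Z$ is at most $1$. Tracing those out first shows that $\Pi-\Pi'$ has norm at most $n\delta_j$ for the weight $\theta\circ\Tr_{Z^n}$, while $\Pi$ and $\Pi'$ have norm at most $1$. The functionals \eqref{eq:mom} for $f$ and $f'$ are thus within $2n\delta_j$ of each other.

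  The $(j+1)$-st system is $(A',\varphi',f')$, where $\varphi'$ is the restriction of $\theta$ to the new factors, mixed with a small multiple of a faithful invariant state. If the multiple is small enough, the inductive inequalities hold and the functionals $\omega_n$ of consecutive systems differ by at most $3n\delta_j$. So these functionals converge in norm. The limits, again denoted by $\omega_n$, are normal, and $\omega_1(1)\ge c^2/4$.

  \medskip

  {\bf Step 2: decomposition.} Let $Q:=Z\oplus\one$. In each system the operator $f\oplus(1-\Tr_Zf^2)^{1/2}\in\End(QA)$ has a square of trace $1$. Used in place of $f$ in \eqref{eq:mom}, it gives compatible permutation-invariant states on $\End(Q^n)$ for $n\le 2^j$. A weak$^*$ cluster point as $j\to\infty$ is an exchangeable state $\omega$ on $Q$, whose restriction to the corner $\End(Z^n)$ is $\omega_n$.

  The exchangeable states on $Q$ form a compact convex set. Its extreme points $\chi$ are multiplicative, because for $0\le y\le 1$ the family $\chi(y\otimes\,\cdot\,)$ is compatible, permutation-invariant and dominated by $\chi$. The multiplicative states form a closed subset, so $\omega$ is the barycenter of a probability measure $\nu$ on them.

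  By (R2) there are type I factors $\End(Z^n)\otimes 1\subseteq\mathcal B_n\subseteq\End(Z^{n+1})$. Let $(p_{n,i})_i$ be a sequence of finite-rank projections of $\mathcal B_n$ increasing to its unit. Since $\omega_{n+1}$ is normal, monotone convergence gives $\chi(p_{n,i})\to\chi(1_{Z^{n+1}})$ for all $n$ and $\nu$-almost all $\chi$. Such a $\chi$ is normal on every $\mathcal B_n$. Since $\omega_1(1)>0$, we can choose one with $t:=\chi(1_Z)>0$. On $\End(Z^n)$ we have $\chi(x)=t^{-1}\chi(x\otimes 1_Z)$, so the states $t^{-n}\chi|_{\End(Z^n)}$ are normal. They form a multiplicative exchangeable state on $Z\cong\Omega$.
\end{proof}

\subsection{Reduction to the compact case}\label{subse:finite}

\begin{proof}[Proof of Theorem \ref{th:exist}]
  Fix a state $\chi$ as in Proposition \ref{pr:exch}.

  \medskip

  {\bf Step 1: morphisms with auxiliary factors.} Let $\cP$ have the objects of $\cC$. The space $\cP(X,Y)$ is the inductive limit of the spaces $\Hom(X\Omega^n,Y\Omega^n)$ along $x\mapsto x\otimes 1$, modulo permutations of the auxiliary factors $\Omega$. To compose or tensor two morphisms, place them on {\it disjoint} sets of auxiliary factors and then compose or tensor in $\cC$. This makes $\cP$ a symmetric tensor $*$-category, with an obvious functor from $\cC$.

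  Let $\fN(X)$ and $\fM(X)$ be the images in $\cP(X):=\cP(X,X)$ of $\bigcup_n\fn(X;\Omega^n)$ and $\bigcup_n\fm(X;\Omega^n)$. The first is a left ideal, and the second is a $*$-subalgebra containing $\fN(X)^*\fN(X)$. The functional $\tau:=\chi\circ\Tr_X$ on $\fM(X)$ is tracial by Lemma \ref{le:ident}(a), and $\tau(a\otimes b)=\tau(a)\tau(b)$ because $\chi$ is multiplicative. We claim that
  \begin{equation}\label{eq:pos}
    0\le\tau(a^*x^*xa)\le\|x\|^2\tau(a^*a),\qquad a\in\fN(X),\ x\in\cP(X),
  \end{equation}
  where $\|x\|$ is the norm of any representative. To see this, let $a_m$ and $x_m$ be the averages of $m$ copies of representatives of $a$ and $x$, placed on disjoint auxiliary factors. Expand $\chi(\Tr_X(a_m^*x_m^*x_ma_m))$, where the product is now taken in $\cC$. The terms are uniformly bounded, and those with distinct indices equal $\tau(a^*x^*xa)$. So that number is the limit as $m\to\infty$, and \eqref{eq:pos} follows.

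  \medskip

  {\bf Step 2: completion.} By \eqref{eq:pos}, $\cP(X)$ acts by bounded operators on the Hilbert-space completion of $\fN(X)$. This action is ultraweakly continuous on each $\End(X\Omega^n)$, because $\chi$ and the trace are normal. An approximate unit $(e_i)$ of $\fm(X;\Omega)$, which we take to be a sequence, thus acts by contractions converging weakly, hence strongly, to $1$. So $\fM(X)$ is dense, and is a Hilbert algebra modulo its null space. Let $\cD(X)$ be its left von Neumann algebra. It carries an nfs trace extending $\tau$, and it contains the image of each $x\in\cP(X)$, which is the limit of the $e_ixe_i$. It is $\sigma$-finite, since the $e_i^2$ have finite trace.

  A trace-preserving $*$-homomorphism of Hilbert algebras extends to a normal embedding of their von Neumann algebras. We use this twice.
  \begin{itemize}
  \item By (T1), an isometry $v:X\to Y$ of $\cC$ identifies $\cD(X)$ with $vv^*\cD(Y)vv^*$. So the corners of the algebras $\cD(X\oplus Y)$ are the morphism spaces of a $W^*$-category $\cD$.
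  \item There are normal embeddings $\cD(X)\mathbin{\overline\otimes}\cD(Y)\to\cD(XY)$. They are unital and extend the tensor product of $\cP$, because the tensor product of two approximate units converges to $1$.
  \end{itemize}
  The axioms of a symmetric tensor category pass from $\cP$ to $\cD$ by normality, and $\cC\to\cD$ is a tensor functor. We adjoin subobjects to $\cD$.

  Since $\tau$ is a character of $\fM(\one)=\cP(\one)$, we have $\cD(\one)=\bC$. Also $\cD(\Omega)\ne 0$. Indeed, let $s\in\cP(\Omega)$ be the class of the flip of $\Omega$ with one auxiliary factor. By (T4) and normality, $\tau(e_ise_i)=\chi((e_i)_{12}(e_i)_{13})\to 1$.

  \medskip

  {\bf Step 3: conjugates.} For a morphism $r:\one\to EP$ of $\cD$ put $z(r):=r^*\Sigma_{PP'}r\in\cD(P)$. Call $P$ {\it finite} if $z(r)=1_P$ for some $E$ and $r$. Since $z((1\otimes h)r)=hz(r)h^*$, finite objects are closed under subobjects. They are also closed under tensor products and finite direct sums, and include $\one$.

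  The equation $z(r)=1_P$ is the first identity in Theorem \ref{th:dr}. The left-hand side of the second is the self-adjoint element $p:=r^*\Sigma_{EE'}r$ of $\cD(E)$. The first identity implies $(p\otimes 1)r=r$, and hence $p^2=p$. So both identities hold with $\overline P$ the range of $p$, which is again finite. Theorem \ref{th:dr} therefore applies to the finite objects, and gives a faithful symmetric tensor $*$-functor from them to finite-dimensional Hilbert spaces.

  Let $a\in\fm(X;\Omega)$ be implemented by $r:\Omega\to EX\Omega$. We can regard $r$ as a morphism $\one\to EX$ of $\cP$, and then \eqref{eq:zig} says exactly that $z(r)=aa^*$. Multiplying $r$ by a suitable function of $aa^*$ shows that the spectral projections $1_{[t,\infty)}(aa^*)\in\cD(X)$, for $t>0$, have finite range. Taking $a=e_i$, we see that these projections have supremum $1$. Every non-zero projection of $\cD(X)$ thus has a non-zero subprojection equivalent to a subprojection of one of them. By exhaustion, every object of $\cD$ is a countable direct sum of finite ones.

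  The functor on finite objects consequently extends, by direct sums, to a faithful tensor functor $\cD\to\Hilb$. Let $F$ be its composition with $\cC\to\cD$. Then $F\Omega\ne 0$, so by (R1) $F$ annihilates no non-zero object. Being normal, it is faithful.
\end{proof}

\section{Reconstructing the group}\label{se:group}

\subsection{Isomorphisms of fiber functors}

For fiber functors $F$ and $F'$, let $\Iso(F,F')$ be the set of unitary monoidal natural isomorphisms, with the strong topology of their components at $\Omega$. Put $\Aut(F):=\Iso(F,F)$, $H:=F\Omega$ and $H':=F'\Omega$.

\begin{theorem}\label{th:group}
  Let $F$ be a fiber functor on a Haar category, and let $G:=\Aut(F)$.
  \begin{enumerate}[(a)]
  \item Every fiber functor is isomorphic to $F$.
  \item $F(\End(\Omega))$ is the commutant of $G$ in $B(H)$.
  \item $G$ is locally compact and second-countable, and $H\cong\lambda_G^{\oplus\infty}$.
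  \end{enumerate}
  Consequently $F$ lifts to a tensor functor $\cC\to\Rep(G)$ which restricts to an equivalence $\cC_{reg}\simeq\Rep(G)_{reg}$.
\end{theorem}

The proof consists in showing that the recovery maps of Proposition \ref{pr:rec} are averages over $\Iso(F,F')$. We first need ways of recognizing the elements of that set.

\begin{lemma}\label{le:ext}
  Evaluation at $\Omega$ identifies $\Iso(F,F')$ with the set of unitaries $g:H\to H'$ such that
  \begin{equation}\label{eq:gl}
    g^{\otimes n}F(t)=F'(t)g^{\otimes m}\quad\text{for all }t\in\Hom(\Omega^m,\Omega^n),\ m,n\ge 1.
  \end{equation}
  In particular $\Iso(F,F')$ is a Polish space, and $\Aut(F)$ is a Polish group acting continuously on every $FX$.
\end{lemma}
\begin{proof}
  Such a $g$ determines natural unitaries $g_A$ for all $A\cong\Omega$, with $g_{AB}=g_A\otimes g_B$. For $X\ne 0$ put $u:=g_{X\Omega}(1\otimes g^*)$. The unitary $g_{X\Omega\Omega}=g_{X\Omega}\otimes g$ commutes with the flip of the last two factors, so $u_{12}=u_{13}$. Hence $g_{X\Omega}=g_X\otimes g$ for a unique unitary $g_X$, which depends continuously on $g$. Naturality and monoidality of $(g_X)$ follow upon tensoring with $\Omega$. Finally, the conditions \eqref{eq:gl} are closed.
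\end{proof}

The algebra $F(\End(\Omega))$ is properly infinite and $H$ is separable, so we can fix a cyclic unit vector $\xi\in H$ for it. We write $\omega_\eta$ for the vector state of $\eta$.

\begin{lemma}\label{le:orbit}
  Let $\rho$ be a normal state on $B(H')$ such that $\rho^{\otimes n}\circ F'=\omega_\xi^{\otimes n}\circ F$ on $\End(\Omega^n)$ for all $n$. Then $\rho=\omega_{g\xi}$ for a unique $g\in\Iso(F,F')$.
\end{lemma}
\begin{proof}
  We have $\rho^{\otimes 2}(\Sigma)=1$, so $\rho$ is pure, say $\rho=\omega_\eta$. For each $n$ the map $F(t)\xi^{\otimes n}\mapsto F'(t)\eta^{\otimes n}$ extends to an isometry of $H^{\otimes n}$ intertwining the actions of $\End(\Omega^n)$. If $g$ is this isometry for $n=1$, then the $n$-th one is $g^{\otimes n}$.

  Fix a unitary $v:\Omega\to\Omega^2$ and put $k:=F'(v)^*(g\otimes g)F(v)$. Since $g^{\otimes 3}$ intertwines $(v\otimes 1)(1\otimes v)^*$, we have $k\otimes g=g\otimes k$. So $k$ is a multiple of $g$ by a scalar of modulus one, and exactly one choice of the phase of $\eta$ makes $k=g$. With that choice \eqref{eq:gl} holds.

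  It remains to see that $g$ is onto. Let $x\in\fm(\Omega;\Omega)$ be positive, $\zeta\in H$, and $(e_i)$ an orthonormal basis of $H$. By Lemma \ref{le:pres} for $F$,
  \begin{equation*}
    \sum_i\langle F'(x)(ge_i\otimes g\zeta),ge_i\otimes g\zeta\rangle=\langle F(\Tr_\Omega x)\zeta,\zeta\rangle=\langle F'(\Tr_\Omega x)g\zeta,g\zeta\rangle.
  \end{equation*}
  By the same lemma for $F'$, the right-hand side is the analogous sum over a full orthonormal basis of $H'$. So $F'(x)$ vanishes on $(gH)^\perp\otimes gH$. Letting $x\to 1$ gives $gH=H'$.
\end{proof}

Apply Proposition \ref{pr:rec} to $F'$, with $A=\Omega$, $E=\bC$ and any faithful normal state on $B(H')$. For a normal state $\phi$ on $B(H)$ define
\begin{equation*}
  \Theta^\phi_n:B(H'^{\otimes n})\to B(H^{\otimes n}),\qquad\Theta^\phi_n(y):=(\id\otimes\phi)\,F\big(\cR_{\Omega^n}(y\otimes 1)\big).
\end{equation*}

\begin{proposition}\label{pr:int}
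  There is a unique Borel probability measure $\mu_\phi$ on $\Iso(F,F')$ such that
  \begin{equation}\label{eq:int}
    \Theta_n^\phi(y)=\int(g^{\otimes n})^*\,y\,g^{\otimes n}\ \mathrm d\mu_\phi(g)\quad\text{for all $n$ and $y$}.
  \end{equation}
\end{proposition}
\begin{proof}
  The $\Theta_n^\phi$ are normal unital completely positive $\End(\Omega^n)$-bimodule maps, and $\Theta^\phi_{n+1}(1\otimes y)=1\otimes\Theta^\phi_n(y)$. So the states $\omega_\xi^{\otimes n}\circ\Theta_n^\phi$ on $B(H'^{\otimes n})$ are normal, compatible and permutation-invariant. By the theorem of Hudson and Moody \cite{hm}, any such family equals $\int\rho^{\otimes n}\,\mathrm d\mu(\rho)$ for a unique Borel probability measure $\mu$ on the normal states of $B(H')$.

  For self-adjoint $t\in\End(\Omega^n)$, the function $\rho\mapsto\rho^{\otimes n}(F'(t))$ has mean $\omega_\xi^{\otimes n}(F(t))$. Applying this to $t\otimes t$ shows that its variance is zero. Letting $t$ range over countable ultraweakly dense sets, we find that almost every $\rho$ satisfies the hypothesis of Lemma \ref{le:orbit}.

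  The map $g\mapsto\omega_{g\xi}$ is a continuous injection of Polish spaces, hence a Borel isomorphism onto its image. It transports $\mu$ to a measure $\mu_\phi$, which is the only one for which the two sides of \eqref{eq:int} agree under all $\omega_\xi^{\otimes n}$. Both sides are $\End(\Omega^n)$-bimodule maps and $\xi^{\otimes n}$ is cyclic, so they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:group}]
  Part (a) holds because $\Iso(F,F')$ carries a probability measure. For the rest we take $F'=F$.

  \medskip

  {\bf The commutant of $G$.} Let $y\in B(H)$ commute with $G$. By \eqref{eq:int} we have $\Theta_1^\phi(y)=y$ for all $\phi$, so $y\otimes 1=F(\cR_\Omega(y\otimes 1))$. After a flip, $1\otimes y=F(t)$ for some $t\in\End(\Omega^2)$, and $t_{13}=t_{23}$ because $F$ is faithful. For $a,b\in\fn(\Omega;\Omega)$ the equality $(at)_{13}=a_{13}t_{23}$ shows, by (T1) and (T2), that $at\in\fn(\Omega;\Omega)$. Lemma \ref{le:pres} then gives
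  \begin{equation*}
    F(\Tr_\Omega(b^*a))\,y=F(\Tr_\Omega(b^*at))\in F(\End(\Omega)).
  \end{equation*}
  The elements $\Tr_\Omega(b^*a)$ span a weakly dense subspace of $\End(\Omega)$ by (M1), so $y\in F(\End(\Omega))$. This is (b).

  \medskip

  {\bf Local compactness.} By uniqueness, $\mu_\phi$ is affine in $\phi$. So there is a normalized positive-operator-valued measure $\mathsf E$ on $G$ with $\phi(\mathsf E(S))=\mu_\phi(S^{-1})$. The operators $F(\cR_{\Omega^n}(y\otimes 1))$ commute with $G$. Hence for $h\in G$ and $\phi':=\phi(h\cdot h^*)$ we have $\Theta_n^{\phi'}(y)=(h^{\otimes n})^*\Theta_n^\phi(y)h^{\otimes n}$. By uniqueness again, $\mu_{\phi'}$ is the right translate of $\mu_\phi$ by $h$, that is,
  \begin{equation*}
    h\,\mathsf E(S)\,h^*=\mathsf E(hS).
  \end{equation*}
  For faithful $\phi$, the probability measure $\phi\circ\mathsf E$ is thus quasi-invariant under all left translations. A Polish group carrying such a measure is locally compact, by the Mackey--Weil theorem \cite[Theorem 7.1]{mack}.

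  \medskip

  {\bf The regular representation.} The minimal Naimark dilation of $\mathsf E$ is a system of imprimitivity based on $G$. So $H$ embeds in $\lambda_G^{\oplus\infty}$ by the imprimitivity theorem (see \cite{cat}). The closed span $L\subseteq L^2(G)$ of the images of all intertwiners $H\to L^2(G)$ is therefore non-zero. As $H\cong H^{\oplus\infty}$, it remains to prove that $L=L^2(G)$.

  Let $r:\Omega\to E\Omega^2$ implement $a\in\fn(\Omega;\Omega)$, and let $r_0:H\to\overline H\otimes H^{\otimes 2}$ be the intertwiner attached to $F(a)$ by \eqref{eq:transp}. By \eqref{eq:pres}, the map
  \begin{equation*}
    (1\otimes\eta^*)r_0\zeta\mapsto(1\otimes\eta^*)F(r)\zeta,\qquad\zeta\in H,\ \eta\in H^{\otimes 2},
  \end{equation*}
  extends to an isometric intertwiner from a subrepresentation of $\overline H$ into $FE$. As $a$ runs through an approximate unit, these subrepresentations span a dense subspace of $\overline H$. Since $FE\otimes H\cong H$ by (R1), it follows that $\overline H\otimes H$ embeds in a multiple of $H$. So does $H\otimes H$.

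  Let $K$ be $H$ or $\overline H$, and let $\zeta\in K$. The map $\eta\otimes f\mapsto\big(g\mapsto\langle\eta,g\zeta\rangle f(g)\big)$ is a bounded intertwiner $K\otimes L\to L^2(G)$, and by the preceding paragraph its image lies in $L$. So $L$ is stable under multiplication by the matrix coefficients of $H$ and their conjugates. These separate the points of $G$, hence generate $L^\infty(G)$. Being also non-zero and translation-invariant, $L$ is all of $L^2(G)$. This proves (c).

  The last assertion follows from (b) and (c) by passing to subobjects.
\end{proof}

\subsection{The full representation category}

The axioms cannot force $\cC$ to contain every representation of $G$, since subcategories of $\Rep(G)$ can satisfy them too. The remaining representations are recovered in the way that $C_b(X)$ is recovered from $C_0(X)$.

\begin{definition}\label{def:sat}
  A {\it multiplier} of $\cC_{reg}$ is a normal $*$-functor $T:\cC_{reg}\to\cC_{reg}$ together with natural unitaries $c_{A,B}:T(AB)\to T(A)B$ satisfying $c_{A,BC}=(c_{A,B}\otimes 1)c_{AB,C}$. Morphisms of multipliers are bounded natural transformations compatible with the $c_{A,B}$. The category $\cC$ is {\it saturated} if $X\mapsto X\otimes-$ is an equivalence from $\cC$ to the category of multipliers of $\cC_{reg}$.
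\end{definition}

\begin{theorem}\label{th:sat}
  $\Rep(G)$ is saturated for every locally compact $G$. The functor $\cC\to\Rep(\Aut(F))$ of Theorem \ref{th:group} is an equivalence if and only if $\cC$ is saturated.
\end{theorem}
\begin{proof}
  The second statement follows from the first, because the equivalence $\cC_{reg}\simeq\Rep(G)_{reg}$ identifies the multiplier categories, compatibly with the functors $X\mapsto X\otimes-$.

  For any bounded linear map $x:A\to B$ between representations, define $\widetilde x\in\Hom(A\lambda_G,B\lambda_G)$ as in Example \ref{ex:rep}. The morphisms $y$ of this form are exactly those commuting with $1\otimes L^\infty(G)$. Equivalently, $y\otimes 1$ commutes with the morphisms $1\otimes\widetilde f$, for $f\in L^\infty(G)\subseteq B(\lambda_G)$.

  A multiplier $(T,c)$ preserves this last condition. So it extends to a normal $*$-functor on {\it all} bounded linear maps between objects of $\Rep(G)_{reg}$, by $\widetilde{T(x)}:=cT(\widetilde x)c^*$. A normal $*$-functor on Hilbert spaces is isomorphic to $X\otimes-$ for a Hilbert space $X$, and we identify the two. The extension is $G$-equivariant, since conjugating $x$ by an element of $G$ amounts to conjugating $\widetilde x$ by a right translation, which is an endomorphism of $\lambda_G$. Hence $G$ acts on $T(A)=X\otimes A$ diagonally, through a representation on $X$ that does not depend on $A$.

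  We have $\widetilde{1\otimes x}=1\otimes\widetilde x$ and $\widetilde{x\otimes 1}=(1\otimes\Sigma)(\widetilde x\otimes 1)(1\otimes\Sigma)$. It follows that $c_{A,B}$ is natural for all bounded linear maps in both variables. So $c_{A,B}=u\otimes 1$ for a single unitary $u$ of $X$, and the identity required of $c$ reads $u=u^2$. Thus $u=1$, and the multiplier is $X\otimes-$. Likewise, a morphism of multipliers is natural for the extended functors, so it is given by a unique intertwiner.
\end{proof}

\begin{corollary}\label{cor:bij}
  Let $G$ and $G'$ be locally compact groups.
  \begin{enumerate}[(a)]
  \item Every faithful tensor functor $\Rep(G)\to\Rep(G')$ is isomorphic to restriction along a continuous homomorphism $G'\to G$, unique up to conjugacy.
  \item $G\mapsto\Rep(G)$ is a bijection from isomorphism classes of locally compact groups to equivalence classes of saturated Haar categories.
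  \end{enumerate}
\end{corollary}
\begin{proof}
  By Tatsuuma's theorem \cite{tat}, the unitaries $u\in\lambda_G(G)''$ with coproduct $u\otimes u$ are the $\lambda_G(g)$, and $\lambda_G$ is a homeomorphism onto them. So the automorphism group of the forgetful functor of $\Rep(G)$ is $G$.

  A functor as in (a), followed by the forgetful functor of $\Rep(G')$, is a fiber functor on which $G'$ acts continuously. By Theorem \ref{th:group}(a) it is isomorphic to the forgetful functor of $\Rep(G)$, and the isomorphism is unique up to $G$. This gives (a). Applying (a) to an equivalence and its inverse gives injectivity in (b). The rest of (b) is Example \ref{ex:rep} together with Theorems \ref{th:exist}, \ref{th:group} and \ref{th:sat}.
\end{proof}

\begin{remark}
  Faithfulness is automatic for compact groups, but cannot be omitted here. Sending a representation of $\bR$ to the closed span of its eigenvectors is a tensor functor that annihilates $\lambda_{\bR}$.
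\end{remark}

\begin{remark}
  We end where we began, with the center. By Lemma \ref{le:ext} and Theorem \ref{th:group}(b), the unitary monoidal automorphisms of the identity functor of $\cC_{reg}$ are the elements of $G$ that commute with $G$. So for every Haar category they form the group $Z(G)$. For compact $G$ these automorphisms are the characters of the chain group, and this is the chain-center duality of \cite{mug}.
\end{remark}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}

\bibitem{ac} L. Accardi and C. Cecchini, Conditional expectations in von Neumann algebras and a theorem of Takesaki, {\it J. Funct. Anal.} 45 (1982), 245--273.

\bibitem{bs} S. Baaj and G. Skandalis, Unitaires multiplicatifs et dualit\'e pour les produits crois\'es de $C^*$-alg\`ebres, {\it Ann. Sci. \'Ecole Norm. Sup.} 26 (1993), 425--488.

\bibitem{nb} H. Barnum, C. M. Caves, C. A. Fuchs, R. Jozsa and B. Schumacher, Noncommuting mixed states cannot be broadcast, {\it Phys. Rev. Lett.} 76 (1996), 2818--2821.

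\bibitem{bl} H. Baumg\"artel and F. Lled\'o, Duality of compact groups and Hilbert $C^*$-systems for $C^*$-algebras with a nontrivial center, {\it Internat. J. Math.} 15 (2004), 759--812.

\bibitem{cat} U. Cattaneo, On Mackey's imprimitivity theorem, {\it Comment. Math. Helv.} 54 (1979), 629--641.

\bibitem{chi} A. Chirvasitu, Chain-center duality for locally compact groups, arXiv:2109.08116.

\bibitem{del} P. Deligne, Cat\'egories tannakiennes, in {\it The Grothendieck Festschrift II}, Birkh\"auser, 1990, 111--195.

\bibitem{dpr} S. Doplicher, C. Pinzari and J. E. Roberts, An algebraic duality theory for multiplicative unitaries, {\it Internat. J. Math.} 12 (2001), 415--459.

\bibitem{dr} S. Doplicher and J. E. Roberts, A new duality theory for compact groups, {\it Invent. Math.} 98 (1989), 157--218.

\bibitem{en} M. Enock and R. Nest, Irreducible inclusions of factors, multiplicative unitaries, and Kac algebras, {\it J. Funct. Anal.} 137 (1996), 466--543.

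\bibitem{glr} P. Ghez, R. Lima and J. E. Roberts, $W^*$-categories, {\it Pacific J. Math.} 120 (1985), 79--109.

\bibitem{haa} U. Haagerup, Operator valued weights in von Neumann algebras I, {\it J. Funct. Anal.} 32 (1979), 175--206.

\bibitem{hm} R. L. Hudson and G. R. Moody, Locally normal symmetric states and an analogue of de Finetti's theorem, {\it Z. Wahrsch. Verw. Gebiete} 33 (1976), 343--351.

\bibitem{jsv} A. Joyal, R. Street and D. Verity, Traced monoidal categories, {\it Math. Proc. Cambridge Philos. Soc.} 119 (1996), 447--468.

\bibitem{kv} V. A. Kaimanovich and A. M. Vershik, Random walks on discrete groups: boundary and entropy, {\it Ann. Probab.} 11 (1983), 457--490.

\bibitem{ks} H. Kesten and B. P. Stigum, Additional limit theorems for indecomposable multidimensional Galton--Watson processes, {\it Ann. Math. Statist.} 37 (1966), 1463--1481.

\bibitem{mack} G. W. Mackey, Borel structure in groups and their duals, {\it Trans. Amer. Math. Soc.} 85 (1957), 134--165.

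\bibitem{mug} M. M\"uger, On the center of a compact group, {\it Int. Math. Res. Not.} 2004, no. 51, 2751--2756.

\bibitem{petz84} D. Petz, A dual in von Neumann algebras with weights, {\it Quart. J. Math. Oxford} 35 (1984), 475--483.

\bibitem{petz86} D. Petz, Sufficient subalgebras and the relative entropy of states of a von Neumann algebra, {\it Comm. Math. Phys.} 105 (1986), 123--131.

\bibitem{pr} C. Pinzari and J. E. Roberts, Regular objects, multiplicative unitaries and conjugation, {\it Internat. J. Math.} 13 (2002), 625--665.

\bibitem{rw} G. A. Raggio and R. F. Werner, Quantum statistical mechanics of general mean field systems, {\it Helv. Phys. Acta} 62 (1989), 980--1003.

\bibitem{sto} E. St{\o}rmer, Symmetric states of infinite tensor products of $C^*$-algebras, {\it J. Funct. Anal.} 3 (1969), 48--68.

\bibitem{tak69} M. Takesaki, A characterization of group algebras as a converse of Tannaka--Stinespring--Tatsuuma duality theorem, {\it Amer. J. Math.} 91 (1969), 529--564.

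\bibitem{tak2} M. Takesaki, {\it Theory of Operator Algebras II}, Springer, 2003.

\bibitem{tat} N. Tatsuuma, A duality theorem for locally compact groups, {\it J. Math. Kyoto Univ.} 6 (1967), 187--293.

\end{thebibliography}

\end{document}
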